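\documentclass[reqno,11pt]{amsart}

\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\PSL}{PSL}

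\title{A power saving for equiangular lines with a fixed angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_\alpha(d)$ be the largest number of lines in $\mathbb{R}^d$ with common angle $\arccos\alpha$, and let $k$ be the least order of a graph with spectral radius $\lambda=(1-\alpha)/(2\alpha)$. Jiang, Tidor, Yao, Zhang, and Zhao proved that $N_\alpha(d)=\lfloor k(d-1)/(k-1)\rfloor$ for doubly exponentially large $d$, and that $N_\alpha(d)=d+O(d/\log\log d)$ if there is no such graph. We reduce the error term to $O(d^{1-c})$ with $c=c(\alpha)>0$, and show that it can be as large as $d^{1/4}$. We also prove the exact formula for all $d\ge\exp(C\lambda\sqrt k)$.

The proofs rest on two results about graphs. A number above $3/\sqrt2$ is the spectral radius of a graph if and only if it is a totally real algebraic integer with no conjugate of larger absolute value. The second eigenvalue of a connected $n$-vertex graph of maximum degree $\Delta$ has multiplicity $O(\Delta n/\log^2 n)$.
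\end{abstract}

\maketitle

\section{Introduction}

Lines through the origin of $\RR^d$ are \emph{equiangular} when every two of them meet at the same angle. For $0<\alpha<1$, write $N_\alpha(d)$ for the size of the largest such family with angle $\arccos\alpha$. The study of this function for fixed $\alpha$ goes back to Lemmens and Seidel~\cite{LS73}, who settled $\alpha=1/3$, and to Neumaier~\cite{Neu89}, who settled $\alpha=1/5$ in high dimensions. Work of Bukh~\cite{Bukh16}, of Balla, Dr\"axler, Keevash, and Sudakov~\cite{BDKS18}, and of Jiang and Polyanskii~\cite{JP20} led to the following parameter. Eigenvalues of a graph $G$ are those of its adjacency matrix $A_G$, listed as $\lambda_1(G)\ge\lambda_2(G)\ge\cdots$.

\begin{definition}[\cite{JP20}]
The \emph{spectral radius order} $k(\lambda)$ of $\lambda>0$ is the least number of vertices of a graph $G$ with $\lambda_1(G)=\lambda$, and is $\infty$ if there is no such graph.
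\end{definition}

Put $\lambda=(1-\alpha)/(2\alpha)$ and $k=k(\lambda)$. Jiang, Tidor, Yao, Zhang, and Zhao~\cite{JTYZZ} proved that $N_\alpha(d)=\floor{k(d-1)/(k-1)}$ for $d>2^{2^{C\lambda k}}$ when $k<\infty$, and that $N_\alpha(d)=d+O_\alpha(d/\log\log d)$ when $k=\infty$. They asked for the true threshold in the first case and the true error term in the second.

Balla~\cite{Balla} lowered the threshold to $2^{2^{Ck\log(1/\alpha)}}$. For the angles $\alpha=1/(2k-1)$, Balla and Buci\'c~\cite{BB} lowered it to $2^{k^{O(1)}}$. The error term is bounded unless $\lambda$ is a totally real algebraic integer that is the largest of its conjugates~\cite{JP20}, and it is also bounded for $\lambda<3/\sqrt2$, by work of Ge and Liu~\cite{GL}. It was conjectured to be bounded in all cases, but Schildkraut~\cite{Sch} found angles for which it is $\Omega(\log\log d)$. To our knowledge, $O(d/\log\log d)$ has remained the best general upper bound.

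We improve both parts of the theorem of \cite{JTYZZ}, with no restriction on the angle.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\alpha\in(0,1)$, $\lambda=(1-\alpha)/(2\alpha)$, and $k=k(\lambda)$.
\begin{enumerate}[(a)]
\item If $k<\infty$, then $N_\alpha(d)=\floor{k(d-1)/(k-1)}$ for all $d\ge\exp(C\lambda\sqrt k)$, where $C$ is an absolute constant.
\item If $k=\infty$, then $N_\alpha(d)=d+O_\alpha(d^{\gamma})$ for some $\gamma=\gamma(\alpha)<1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The exponent in (b) is explicit. One can take $\gamma=0$ unless $\lambda>3/\sqrt2$ is a totally real algebraic integer that is the largest of its conjugates and has a conjugate $-\mu<-\lambda$. In that case one can take $\gamma=\max\{0,\,2-\log\mu/\log\lambda\}$.
\end{remark}

Since the integer $k-1$ has spectral radius order $k$, part (a) has the following special case.

\begin{corollary}\label{cor:odd}
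There is an absolute constant $C$ such that $N_{1/(2k-1)}(d)=\floor{k(d-1)/(k-1)}$ for all integers $k\ge2$ and $d\ge\exp(Ck^{3/2})$.
\end{corollary}

A power of $d$ is the correct form for the error term in (b). The next result improves Schildkraut's $\log\log d$ to a polynomial, along a sequence of dimensions.

\begin{theorem}\label{thm:lower}
There are infinitely many $\alpha$ such that $k((1-\alpha)/(2\alpha))=\infty$ and $N_\alpha(d)\ge d+d^{1/4}$ for infinitely many $d$.
\end{theorem}

\section{Proof ideas}

As in \cite{BDKS18,JTYZZ}, we pick a unit vector on each line and form the \emph{associated graph}, whose edges are the pairs with inner product $-\alpha$. The task is then to bound the multiplicity of $\lambda$ as the second eigenvalue of a connected graph. Here we state the ingredients and explain where they come from.

\smallskip

\emph{Which numbers are spectral radii.} To make use of the hypothesis $k=\infty$, we need to know why a number can fail to be a spectral radius. Above a small constant, the only obstructions are the obvious ones.

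\begin{theorem}\label{thm:realize}
Let $\lambda>3/\sqrt2$. Then $k(\lambda)<\infty$ if and only if $\lambda$ is an algebraic integer all of whose conjugates are real and lie in $[-\lambda,\lambda]$.
\end{theorem}

Every totally real algebraic integer is \emph{some} eigenvalue of a graph, by Estes~\cite{Estes}, and even of a tree, by Salez~\cite{Salez}. Lind~\cite{Lind} characterized the spectral radii of directed graphs. For undirected graphs, Ding, Ge, and Liu~\cite{DGL} settled the cases where $\lambda$ is quadratic or at most $2$, and they note that the condition in Theorem~\ref{thm:realize} is not sufficient for every $\lambda$. Dong~\cite{Dong} studies the problem under a degree constraint.

Like Lind, we look for a positive eigenvector with entries in a number field, viewed in all of its embeddings at once. First we build pendant trees with approximately prescribed effect in every embedding (Section~\ref{sec:trees}). This uses the tree recursion that also underlies \cite{Salez}, together with Shearer's greedy caterpillars~\cite{Shearer}. Then linear programming duality and a compactness argument show that finitely many local pieces fit together exactly (Section~\ref{sec:exact}).

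\smallskip

\emph{A negative conjugate.} Conjugate eigenvalues have equal multiplicities, a fact exploited for equiangular lines in \cite{LS73,JP20,DLY}. Suppose that $\lambda>3/\sqrt2$ is a repeated second eigenvalue of a connected graph and $k(\lambda)=\infty$. Theorem~\ref{thm:realize} then forces a conjugate below $-\lambda$. Since odd powers of $A_G$ have nonnegative trace, that conjugate cannot occur often.

\begin{theorem}\label{thm:fixed}
For every $\lambda>0$ with $k(\lambda)=\infty$ there is $\gamma\in[0,1)$ with the following property. If $G$ is a connected $n$-vertex graph with maximum degree at most $\Delta$ and $\lambda_2(G)=\lambda$, then $\lambda$ has multiplicity $O_{\lambda,\Delta}(n^\gamma)$.
\end{theorem}

\emph{Isotropic position.} Part (a) needs a multiplicity bound valid for every $\lambda$.

\begin{theorem}\label{thm:mult}
Let $G$ be a connected $n$-vertex graph with maximum degree at most $\Delta$. Let $m$ be the multiplicity of $\lambda_2(G)$ and put $\rho=2\abs{E(G)}/m$. Then
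\[
m\le 4(\Delta+1)\rho\exp(2\sqrt\rho).
\]
In particular, $m=O(\Delta n/\log^2n)$.
\end{theorem}

For fixed $\Delta$, the earlier bounds were $O(n/\log\log n)$ in general~\cite{JTYZZ} and $n/\log^{1/5-o(1)}n$ for regular graphs~\cite{MRS}. Those proofs count closed walks, and so they also count the eigenvalues near $\lambda_2$. For that count, $n/\log\log n$ is sharp~\cite{HSZZ}. We avoid this barrier by working in the exact eigenspace. We give it an inner product in which the edges of $G$ are evenly spread, using a normalization due to Barthe~\cite{Barthe}, Forster~\cite{Forster}, and Bennett, Carbery, Christ, and Tao~\cite{BCCT}. We then compare the cost of cutting off an eigenvector to a small set with the gain from taking its absolute value.

\smallskip

\emph{Degree reduction.} The associated graph can be taken to have bounded degree~\cite{BDKS18,JTYZZ}. Balla~\cite{Balla} showed that a polynomial in $1/\alpha$ suffices. Section~\ref{sec:switch} contains a short proof of the following crude form of his result.

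\begin{theorem}\label{thm:switch}
For every family of equiangular lines with angle $\arccos\alpha$, the unit vectors can be chosen so that the associated graph has maximum degree at most $6\alpha^{-5}$.
\end{theorem}

\section{Proof of the main theorem}

Let $J$ denote the all-ones matrix. Unit vectors with associated graph $G$ have Gram matrix $2\alpha(\lambda I-A_G+\frac12J)$. Hence $N_\alpha(d)\ge N$ exactly when, for some $N$-vertex graph $G$,
\begin{equation}\label{eq:gram}
\lambda I-A_G+\tfrac12J\ \text{ is positive semidefinite of rank at most } d.
\end{equation}

We begin with the constructions. The empty graph gives $N_\alpha(d)\ge d$. If $k<\infty$, take $\floor{(d-1)/(k-1)}$ disjoint copies of a $k$-vertex graph with spectral radius $\lambda$, and add isolated vertices until $\lambda I-A_G$ has rank $d-1$. This gives $N_\alpha(d)\ge\floor{k(d-1)/(k-1)}$, as in \cite[Proposition 3.2]{JTYZZ}.

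For Theorem~\ref{thm:lower} we use the Eisenstein bigraphs of Evra, Feigon, Maurischat, and Parzanchevski. They play no role in the other results.

\begin{theorem}[{\cite[Section 1.2]{EFMP}}]\label{thm:efmp}
Let $p\equiv2$ and $q\equiv1\pmod3$ be primes. There is a connected bipartite graph with left side $\PSL_3(\mathbb F_q)$, left degrees $p^3+1$, and right degrees $p+1$, such that
\begin{enumerate}[(i)]
\item left multiplication extends to an action of $\PSL_3(\mathbb F_q)$ by automorphisms;
\item the girth exceeds $2\log_pq$;
\item all eigenvalues other than the largest and smallest have absolute value at most $p^{3/2}+p^{1/2}$;
\item the non-backtracking matrix has the eigenvalues $\pm ip^{3/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a prime $p\ge11$ with $p\equiv2\pmod 3$. Let $\varphi=(1+\sqrt5)/2$, $\lambda=(p^3+1)/\varphi$, and $\alpha=1/(2\lambda+1)$. The conjugate $-(p^3+1)\varphi$ of $\lambda$ is less than $-\lambda$, so $k(\lambda)=\infty$.

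Take $q$ large in Theorem~\ref{thm:efmp}. Let $n=\abs{\PSL_3(\mathbb F_q)}<q^8/3$, and let $B$ be the biadjacency matrix, with $n$ rows. By (iv) and the Ihara--Bass formula, the matrix
\[
\begin{pmatrix}(z^2+p^3)I&-zB\\-zB^\intercal&(z^2+p)I\end{pmatrix}
\]
is singular at $z=ip^{3/2}$. Taking a Schur complement shows that $BB^\intercal$ is singular. By (i), its kernel is a representation of $\PSL_3(\mathbb F_q)$. This representation has no nonzero invariant vector, since such a vector would be constant. So it has dimension at least $q^2-1$ by \cite{LaS}.

By (ii), $A_0=BB^\intercal-(p^3+1)I$ is the adjacency matrix of a $p(p^3+1)$-regular graph. By (iii), its eigenvalues on $\one^\perp$ lie in $[-(p^3+1),\,2p^2+p-1]$. The matrix $F=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ has eigenvalues $\varphi$ and $-1/\varphi$. Define a $2n$-vertex graph $G$ by $A_G=A_0\otimes F$.

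As $\varphi(2p^2+p-1)<\lambda$, the matrix $\lambda I-A_G+\frac12J$ is positive semidefinite on the invariant subspace $\one^\perp\otimes\RR^2$, with nullity at least $q^2-1$. On $\one\otimes\RR^2$ it acts as the $2\times2$ matrix $\lambda I-p(p^3+1)F+\frac n2J$. This is positive definite for large $n$, because the quadratic form of $F$ is negative at $(1,-1)$. Thus \eqref{eq:gram} holds with $d=2n-(q^2-1)$. Finally, $d<2q^8/3$ gives $q^2-1\ge d^{1/4}$.
\end{proof}

For the upper bounds we repeatedly use an observation of Balla and Buci\'c \cite[Lemmas 2.2 and 2.3]{BB}. Write $N[S]$ for a vertex set $S$ together with its neighbors.

\begin{lemma}\label{lem:local}
Let $G$ be connected with maximum degree at most $\Delta$, and let $\lambda=\lambda_2(G)$ have multiplicity $m$. If $\lambda_1(G[S])>\lambda$, then all eigenvalues of $G-N[S]$ are less than $\lambda$, and $m\le(\Delta+1)\abs S$. In particular, if some degree exceeds $\lambda^2$, then $m\le(\Delta+1)(\lambda^2+2)$.
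\end{lemma}

\begin{proof}
Let $f$ and $g$ be nonnegative top eigenvectors of $G[S]$ and $G-N[S]$, extended by zero. For some $c>0$, the vector $f-cg$ is orthogonal to the positive top eigenvector of $G$, so its Rayleigh quotient is at most $\lambda$. This quotient is a weighted average of $\lambda_1(G[S])$ and $\lambda_1(G-N[S])$ with positive weights. Hence $\lambda_1(G-N[S])<\lambda$, and interlacing gives $m\le\abs{N[S]}$. For the last claim, let $S$ be the vertex set of a star with $\floor{\lambda^2}+1$ leaves.
\end{proof}

We now deduce the main theorem from Theorems~\ref{thm:fixed}, \ref{thm:mult}, and~\ref{thm:switch}. The reduction to a single component follows \cite{JTYZZ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bounds were given above. Let $N=N_\alpha(d)$. By Theorem~\ref{thm:switch}, some $N$-vertex graph $G$ with maximum degree at most $\Delta=6\alpha^{-5}$ satisfies \eqref{eq:gram}. Put $M=\lambda I-A_G$ and $m=\dim\ker M$. Since $J$ has rank one,
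\begin{equation}\label{eq:Nm}
N\le d+1+m.
\end{equation}
In part (a) we may assume $d\ge4k$. Then both parts hold if $m=0$, so assume $m\ge1$.

Suppose that $\lambda_1(G)=\lambda$. Then $k<\infty$, and exactly $m$ components have spectral radius $\lambda$, so $m\le N/k$. The kernel of $M+\frac12J$ is $\ker M\cap\one^\perp$. It has dimension $m-1$, because $\ker M$ contains a nonzero nonnegative vector. So $N-N/k+1\le d$, that is, $N\le k(d-1)/(k-1)$.

Otherwise some component $H$ has $\lambda_1(H)>\lambda$. Every other component has spectral radius less than $\lambda$. If not, a combination $f\perp\one$ of the two top eigenvectors would have $f^\intercal(M+\frac12J)f<0$. Also, $M$ has at most one negative eigenvalue by \eqref{eq:gram}. Therefore $\lambda=\lambda_2(H)$, with multiplicity $m$.

If $k=\infty$, then Theorem~\ref{thm:fixed} and \eqref{eq:Nm} give $N\le d+O_\alpha(N^\gamma)$, which proves (b).

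Now let $k<\infty$, so that $\lambda\ge1$, and suppose that $N>k(d-1)/(k-1)$. Then \eqref{eq:Nm} gives $m>N/k-2\ge N/(2k)$, and so $d\le2km$. If some degree in $H$ exceeds $\lambda^2$, then Lemma~\ref{lem:local} gives $d=O(k\lambda^7)$. If not, then $2\abs{E(H)}/m\le2k\lambda^2$, and Theorem~\ref{thm:mult} gives
\[
d\le16k^2\lambda^2(\lambda^2+1)\exp\bigl(2\lambda\sqrt{2k}\bigr).
\]
For a large enough $C$, both bounds contradict $d\ge\exp(C\lambda\sqrt k)$.
\end{proof}

\section{Bounding the multiplicity of the second eigenvalue}

We first prove Theorem~\ref{thm:fixed}, assuming Theorem~\ref{thm:realize}. The case $\lambda<3/\sqrt2$ is due to Ge and Liu~\cite{GL}, and we include a proof for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Assume that the multiplicity $m$ is at least $2$. As $\lambda$ is an algebraic integer, $\lambda\ne3/\sqrt2$.

Suppose that $\lambda<3/\sqrt2$. Let $S_L$ be the tree made of three paths of length $L$ with a common end. It is classical that $\lambda_1(S_L)\to3/\sqrt2$ (see \cite{Hoffman}), so we can fix $L$ with $\lambda_1(S_L)>\lambda$. By Lemma~\ref{lem:local}, we may assume that $G$ has no subgraph $S_L$. Take a breadth-first spanning tree, with layers $V_0,V_1,\dots$, and a longest path $P$ in this tree. Every vertex is within distance $L$ of $P$, since otherwise the maximality of $P$ would produce a copy of $S_L$. As $P$ meets each layer at most twice, the layers have size $O_{\lambda,\Delta}(1)$.

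Let $i$ be least such that $V_0\cup\dots\cup V_i$ induces a graph of spectral radius greater than $\lambda$, and delete $V_{i-1}\cup V_i\cup V_{i+1}$. The earlier layers induce a graph of spectral radius less than $\lambda$, by the minimality of $i$ and the Perron--Frobenius theorem. So do the later layers, by Lemma~\ref{lem:local}. Interlacing gives $m=O_{\lambda,\Delta}(1)$.

Suppose now that $\lambda>3/\sqrt2$. Each conjugate of $\lambda$ is an eigenvalue of multiplicity $m\ge2$. Since $\lambda_1(G)$ is simple, each conjugate is real and at most $\lambda$. As $k(\lambda)=\infty$, Theorem~\ref{thm:realize} provides a conjugate $-\mu<-\lambda$. By Lemma~\ref{lem:local}, we may assume that all degrees are at most $\lambda^2$, so $\lambda_1(G)\le\lambda^2$. Let $s$ be the least odd positive integer with $\lambda^s\ge n$. Then
\[
0\le\tr A_G^s\le\lambda^{2s}+n\lambda^s-m\mu^s\le2\lambda^{2s}-m\mu^s .
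\]
So $m\le2(\lambda^s)^{\gamma}\le2(\lambda^2n)^\gamma$, where $\gamma=\max\{0,\,2-\log\mu/\log\lambda\}<1$.
\end{proof}

We turn to Theorem~\ref{thm:mult}. The next lemma is a form of the normalization in \cite{Barthe,Forster,BCCT}.

\begin{lemma}\label{lem:isotropic}
Let $B_1,\dots,B_h$ be linear maps of rank at most $2$ on a real vector space of dimension $m\ge1$. There are a nonzero subspace $F$, an inner product on $F$, and a number $\sigma\le2h/m$ such that $\sum_j\Pi_j=\sigma I$. Here $\Pi_j$ is the orthogonal projection of $F$ with kernel $F\cap\ker B_j$.
\end{lemma}

\begin{proof}
Put $r(F)=\sum_j\dim B_jF$. Among the nonzero subspaces minimizing $\sigma=r(F)/\dim F$, choose $F$ of least dimension $s$. Then $\sigma\le2h/m$, and $r(F')>\sigma\dim F'$ whenever $0\ne F'\subsetneq F$. Identify $F$ with $\RR^s$, discard the maps that vanish on $F$, and write the others as matrices of full row rank. For positive definite $Q$, define
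\[
\Phi(Q)=\sum_j\log\det(B_jQB_j^\intercal)-\sigma\log\det Q .
\]
This function is unchanged when $Q$ is scaled. We claim that it attains a minimum.

Consider a sequence of matrices $Q$ with eigenvalues $q_1\ge\dots\ge q_s=1$ and $q_1\to\infty$. Along a subsequence, their orthonormal eigenbases converge to some $u_1,\dots,u_s$. Let $F_i$ be the span of $u_1,\dots,u_i$, and let $I_j=\{i:B_jF_i\ne B_jF_{i-1}\}$. The vectors $B_ju_i$ with $i\in I_j$ form a basis of $B_jF$. By the Cauchy--Binet formula, eventually $\det(B_jQB_j^\intercal)\ge c\prod_{i\in I_j}q_i$ for a constant $c>0$. Summation by parts gives
\[
\Phi(Q)\ge\sum_{i<s}\bigl(r(F_i)-\sigma i\bigr)\log\frac{q_i}{q_{i+1}}-O(1)\to\infty .
\]
This proves the claim. Change coordinates so that the minimum is at $Q=I$. The derivative vanishes there, which says that $\sum_jB_j^\intercal(B_jB_j^\intercal)^{-1}B_j=\sigma I$.
\end{proof}

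\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $\lambda=\lambda_2(G)$ and $M=\lambda I-A_G$. Apply Lemma~\ref{lem:isotropic} to the maps $f\mapsto(f(u),f(v))$ on $\ker M$, one for each edge $uv$. We obtain $F\subseteq\ker M$ and $\sigma\le\rho$. Norms, adjoints, and traces on $F$ refer to the new inner product.

Define $x_v\in F$ by $f(v)=\langle f,x_v\rangle$ for all $f\in F$. Then $\Pi_{uv}$ projects onto the span of $x_u$ and $x_v$. The set $W=\{v:x_v\ne0\}$ is nonempty, so $\sigma\ge1$. For $v\in W$, put $\hat x_v=x_v/\norm{x_v}$. Every vertex lies on an edge, so
\begin{equation}\label{eq:frame}
\sum_{v\in W}\hat x_v\hat x_v^\intercal\preceq2\sum_{e\in E(G)}\Pi_e=2\sigma I .
\end{equation}
Suppose that the first bound in the theorem fails. Then $m>4(\Delta+1)\sigma\exp(2L)$ for some $L>\sqrt\sigma$. By Lemma~\ref{lem:local},
\begin{equation}\label{eq:small}
\lambda_1(G[S])\le\lambda\quad\text{whenever}\quad\abs S\le4\sigma\exp(2L).
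\end{equation}
For each edge $uv$ of $G[W]$ put $\delta_{uv}=\hat x_u-\hat x_v$, and let
\[
\mathcal E=\sum_{uv\in E(G[W])}\norm{x_u}\norm{x_v}\,\delta_{uv}\delta_{uv}^\intercal .
\]

We check that $\tr\mathcal E>0$. If not, $\hat x_v$ equals a fixed $f\in F$ on a component $S$ of $G[W]$, and $\abs S\le2\sigma$ by \eqref{eq:frame}. The eigenvector $f$ is positive on $S$ and zero on $N[S]\setminus S$, so $\lambda_1(G[S])=\lambda$. In particular $S\ne V(G)$. Adding a neighbor to $S$ raises the spectral radius, contrary to \eqref{eq:small}.

Next we show that every edge $e=ab$ of $G[W]$ satisfies
\begin{equation}\label{eq:edge}
\norm{x_a}\norm{x_b}\norm{\delta_{ab}}^2\le L^{-2}\tr(\Pi_e\mathcal E).
\end{equation}
Assume $\delta_{ab}\ne0$ and consider the eigenvector $f=\delta_{ab}/\norm{\delta_{ab}}$. We have $f(a)=\frac12\norm{x_a}\norm{\delta_{ab}}$ and $f(b)=-\frac12\norm{x_b}\norm{\delta_{ab}}$, so the left side of \eqref{eq:edge} is $4\abs{f(a)f(b)}$. Let $p_v=\norm{\Pi_e\hat x_v}$ on $W$, and $p_v=0$ elsewhere. Then $p_a=p_b=1$ and $\abs{f(v)}\le\norm{x_v}p_v$. Also $\sum_vp_v^2\le4\sigma$, by \eqref{eq:frame}. Put
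\[
\chi_v=\max\{0,\,1+L^{-1}\log p_v\},\qquad g(v)=\chi_vf(v),
\]
with $\chi_v=0$ if $p_v=0$. The support of $g$ has at most $4\sigma\exp(2L)$ vertices. Since $g$ changes sign along $ab$, \eqref{eq:small} gives
\[
0\le\abs g^\intercal M\abs g\le g^\intercal Mg-4\abs{f(a)f(b)},
\]
where these are the usual quadratic forms on $\RR^{V(G)}$. On the other hand, using $Mf=0$ and then the inequality $pp'(\log p-\log p')^2\le(p-p')^2$ for $p,p'>0$, we get
\[
g^\intercal Mg=\sum_{uv\in E(G)}f(u)f(v)(\chi_u-\chi_v)^2\le L^{-2}\sum_{uv\in E(G[W])}\norm{x_u}\norm{x_v}(p_u-p_v)^2 .
\]
As $\abs{p_u-p_v}\le\norm{\Pi_e\delta_{uv}}$, this proves \eqref{eq:edge}. Summing \eqref{eq:edge} over $e$ gives $\tr\mathcal E\le\sigma L^{-2}\tr\mathcal E$, which contradicts $L>\sqrt\sigma$.

For the second bound we may assume that $n$ is large and $\Delta\le\log^2n$. If $\rho\le\frac1{16}\log^2n$, then the first bound gives $2\abs{E(G)}=m\rho=O(\sqrt n\log^6n)$, which is impossible in a connected graph. So $m\le\Delta n/\rho\le16\Delta n/\log^2n$.
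\end{proof}

\section{Approximating with trees}\label{sec:trees}

The condition in Theorem~\ref{thm:realize} is necessary, because the conjugates of an eigenvalue are eigenvalues. In this section and the next we prove that it is sufficient, so fix $\lambda>3/\sqrt2$ satisfying it. Write the conjugates of $\lambda^2$ as $\theta_1^2,\dots,\theta_D^2$, where $\theta_1=\lambda$ and $\theta_2,\dots,\theta_D$ are distinct numbers in $(0,\lambda)$. Note that
\begin{equation}\label{eq:galois}
\text{an even or odd polynomial over $\QQ$ vanishes at $\theta_i$ if and only if it vanishes at $\lambda$.}
\end{equation}

For a tree $T$ with root $o$, consider the odd rational function
\[
g_T(x)=\bigl((xI-A_T)^{-1}\bigr)_{oo}=\frac{\det(xI-A_{T-o})}{\det(xI-A_T)} .
\]
Call $T$ \emph{$\theta$-subcritical} if $\lambda_1(T)<\theta$. In that case $g_T$ is positive and decreasing on $[\theta,\infty)$. If $T$ is $\lambda$-subcritical, then every $g_T(\theta_i)$ is finite and nonzero, by \eqref{eq:galois}. We also allow the empty tree, which has $g_T=0$ and counts as subcritical. Call $T$ \emph{$\theta$-light} if it is $\theta$-subcritical and $g_T(\theta)\le1/\sqrt2$.

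Let $[T_1,\dots,T_j]$ be the tree obtained by joining a new root to the roots of $T_1,\dots,T_j$. Taking a Schur complement gives
\[
g_{[T_1,\dots,T_j]}(x)=\phi_x\bigl(g_{T_1}(x)+\dots+g_{T_j}(x)\bigr),\qquad\text{where }\phi_x(r)=\frac1{x-r}.
\]
It also shows that the new tree is $\theta$-subcritical if all the $T_i$ are and $\sum_i g_{T_i}(\theta)<\theta$. Powers of $\phi_x$ denote iterates.

For $\theta>2$, define $\zeta_\theta\in(0,1)$ by $\zeta_\theta+1/\zeta_\theta=\theta$. If $\zeta_\theta\le\rho<1/\zeta_\theta$, then $\phi_\theta$ is an increasing map of $[0,\rho]$ into itself, and its iterates converge uniformly to $\zeta_\theta$ there. The inequality $\theta>3/\sqrt2$ is equivalent to $\zeta_\theta<1/\sqrt2$. The goal of this section is the following statement.

\begin{proposition}\label{prop:dense}
The closure of the set of vectors $(g_T(\theta_1),\dots,g_T(\theta_D))$, where $T$ ranges over the $\lambda$-subcritical trees, contains $[\zeta_\lambda,\infty)\times\RR^{D-1}$.
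\end{proposition}

The first coordinate is handled by Shearer's greedy construction~\cite{Shearer}. A \emph{caterpillar step} is an operation $T\mapsto[T,\bullet,\dots,\bullet]$ with $j\ge0$ single vertices. It acts on $g_T(x)$ by $r\mapsto\phi_x(r+j/x)$.

\begin{lemma}\label{lem:greedy}
Let $\theta>3/\sqrt2$, $r_0\ge\zeta_\theta$, and $\varepsilon>0$. Some finite sequence of caterpillar steps turns every $\theta$-light tree into a $\theta$-subcritical tree $T$ with $\abs{g_T(\theta)-r_0}<\varepsilon$.
\end{lemma}

\begin{proof}
Write $\zeta=\zeta_\theta$, and note that $\zeta+1/\theta<2\zeta<1/\zeta$. For $n\ge1$, let $\tilde r_n=\theta-1/r_{n-1}\ge\zeta$, and choose the integer $j_n\ge0$ for which $r_n=\tilde r_n-j_n/\theta$ lies in $[\zeta,\zeta+1/\theta)$. The map $h_n(r)=\phi_\theta(r+j_n/\theta)$ is positive, increasing, and convex on $[0,r_n]$. It has $h_n(r_n)=r_{n-1}$ and $h_n'(r_n)=r_{n-1}^2$. So $H_n=h_1\circ\dots\circ h_n$ satisfies
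\[
0\le r_0-H_n(\zeta)\le(r_0\cdots r_{n-1})^2(r_n-\zeta).
\]
It suffices to make the right side less than $\varepsilon$. Indeed, all denominators in $H_n$ stay positive for inputs near $\zeta$, so the steps corresponding to $H_n\circ\phi_\theta^L$ then work for large $L$.

We may assume that $r_n>\zeta$ for all $n$. Then $j_n\ge1$ infinitely often, since otherwise $r_n\to1/\zeta$. Put $q(r)=(r-\zeta)(1/\zeta-r)=\theta r-r^2-1$ and $E_n=(r_0\cdots r_{n-1})^2q(r_n)$. Since $1/\zeta-r_n$ is bounded below, it is enough to show that $E_n\to0$.

Let $n\ge2$. From $q(\tilde r_n)=q(r_{n-1})/r_{n-1}^2$ we get $E_n/E_{n-1}=q(r_n)/q(\tilde r_n)$. This ratio is $1$ when $j_n=0$. When $j_n\ge1$, we use $\tilde r_n\le\theta-1/(\zeta+1/\theta)$ to get
\[
q(\tilde r_n)-q(r_n)=\frac{j_n}\theta\Bigl(\theta-2\tilde r_n+\frac{j_n}\theta\Bigr)\ge\frac1\theta\Bigl(\frac2{\zeta+1/\theta}-\theta+\frac1\theta\Bigr).
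\]
The right side is a positive constant. Indeed, $(\theta-1/\theta)(\zeta+1/\theta)=2+(a^2-a-1)/\theta^2<2$, where $a=\theta\zeta=1+\zeta^2\in(1,3/2)$. As $q$ is bounded above, $E_n$ drops by a fixed factor whenever $j_n\ge1$.
\end{proof}

For the other coordinates we use operations that act as rotations of the circle $\PP=\RR\cup\{\infty\}$. Define polynomials $s_j(x)$ by $s_0=0$, $s_1=1$, and $s_{j+1}=xs_j-s_{j-1}$. Thus $s_j(2\cosh t)=\sinh(jt)/\sinh t$.

\begin{lemma}\label{lem:rotation}
For each $i\ge2$ there are a $\lambda$-subcritical tree $S$, an integer $\ell\ge1$, and $\rho>\zeta_\lambda$ such that the maps $w_x(r)=\phi_x^\ell(r+g_S(x))$ satisfy
\begin{enumerate}[(a)]
\item $\rho+g_S(\lambda)<1/\zeta_\lambda$ and $w_\lambda(\rho)\le\rho$, and
\item $w_{\theta_i}$ is conjugate in $\PSL_2(\RR)$ to an irrational rotation of $\PP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\theta=\theta_i$. If (a) holds, then for each $n\ge1$ we have $w_x^n(0)=g_T(x)$ for a nonempty $\lambda$-subcritical tree $T$. So $w_\theta^n(0)\ne0$, and $w_\theta$ has infinite order. For (b) it therefore suffices that the matrix of $w_\theta$ in $\mathrm{SL}_2(\RR)$ has trace in $(-2,2)$.

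Since $\theta^2$ is irrational, $\theta\notin\{2,3/\sqrt2\}$. If $\theta<2$, take $S$ empty and $\ell=\rho=1$. Otherwise write $\theta=2\cosh t$ with $t>0$. The matrix of $\phi_x^\ell$ is $\left(\begin{smallmatrix}-s_{\ell-1}&s_\ell\\-s_\ell&s_{\ell+1}\end{smallmatrix}\right)$. So $w_\theta$ has trace $2\cosh(\ell t)-g_S(\theta)\sinh(\ell t)/\sinh t$, and we need
\begin{equation}\label{eq:elliptic}
\tanh(\ell t/2)<\frac{g_S(\theta)}{2\sinh t}<\coth(\ell t/2).
\end{equation}

Suppose that $\theta>3/\sqrt2$. Then $\zeta_\theta<2\sinh t=1/\zeta_\theta-\zeta_\theta<1/\zeta_\lambda-\zeta_\lambda$. Choose $b>2\sinh t$ and $\rho>\zeta_\lambda$ with $\rho+b<1/\zeta_\lambda$, and then $\ell$ with $\phi_\lambda^\ell(\rho+b)\le\rho$. Lemma~\ref{lem:greedy} gives a $\theta$-subcritical tree $S$ with $g_S(\theta)$ so close to $2\sinh t$ that \eqref{eq:elliptic} holds and $g_S(\theta)<b$. Since $g_S(\lambda)\le g_S(\theta)$, (a) holds too.

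Finally suppose that $2<\theta<3/\sqrt2$, so that $u=e^{-2t}\in(1/2,1)$. Let $S$ be a path on $p\ge1$ vertices rooted at an end, so $g_S=s_p/s_{p+1}$, and let $\ell=2p+4$. Then \eqref{eq:elliptic} reads $b_p<a_p<1/b_p$, where
\[
a_p=\frac{u(1-u^p)}{(1-u)(1-u^{p+1})},\qquad b_p=\frac{1-u^{p+2}}{1+u^{p+2}} .
\]
As $a_p\to u/(1-u)>1$, there is a least $p\ge1$ with $a_p>b_p$, and we use this $p$. If $p=1$, then $a_1b_1=(u+u^2+u^3)/(1+u+u^3+u^4)<1$. If $p\ge2$, then $1-u\le1-u^{p-1}$ and $1-u<2u^2$ give
\[
\frac{a_p}{a_{p-1}}=1+\frac{u^{p-1}(1-u)^2}{(1-u^{p-1})(1-u^{p+1})}<1+\frac{2u^{p+1}}{1-u^{p+1}}=\frac1{b_{p-1}},
\]
so $a_p<1$. In both cases \eqref{eq:elliptic} holds.

To verify (a), compare $\lambda$ with $\theta_0=3/\sqrt2=2\cosh t_0$, where $e^{t_0}=\sqrt2$. For $j\in\ZZ$, the numbers
\[
c_j=\frac{\cosh((j+1)t_0)}{\cosh(jt_0)}=\cosh t_0+\sinh t_0\tanh(jt_0)
\]
lie in $(1/\sqrt2,\sqrt2)$ and satisfy $\phi_{\theta_0}(c_j)=c_{j-1}$. At $u=1/2$ we have
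\[
a_p=\frac{1-2^{-p}}{1-2^{-p-1}}\le\frac{1-2^{-p-2}}{1+2^{-p-2}}=b_p ,
\]
which says that $g_S(\theta_0)\le c_{p+2}-c_{-p-2}$. Take $\rho=c_{-p-2}$. Then $\rho+g_S(\lambda)\le c_{p+2}<1/\zeta_\lambda$, and $w_\lambda(\rho)\le\phi_{\theta_0}^{2p+4}(c_{p+2})=\rho$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Let $Y$ be the closure in the torus $\PP^{D-1}$ of the set of points $(g_T(\theta_j))_{j\ge2}$ with $T$ $\lambda$-light. It suffices to show that $Y$ is the whole torus. Indeed, Lemma~\ref{lem:greedy} then controls the first coordinate, while its caterpillar steps act on $\PP^{D-1}$ by a homeomorphism. We may assume $D\ge2$.

Let $\phi$ act on $\PP^{D-1}$ by $\phi_{\theta_j}$ in coordinate $j$. Likewise, let $W_i$ act by the maps $w_{\theta_j}$ that Lemma~\ref{lem:rotation} provides for the index $i$. For a large fixed $L$, the following hold.
\begin{enumerate}[(1)]
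\item $\phi(Y)\subseteq Y$.
\item $\phi^L(y+y')\in Y$ for all $y,y'\in Y\cap\RR^{D-1}$.
\item $\phi^LW_i^n\phi^L(Y)\subseteq Y$ for all $i\ge2$ and $n\ge0$.
\end{enumerate}
In each case the corresponding operation on trees preserves $\lambda$-lightness. This follows from $\zeta_\lambda<1/\sqrt2$, from $\sqrt2<1/\zeta_\lambda$, and from Lemma~\ref{lem:rotation}(a).

For $n\ge1$, the point $\phi^n(\infty,\dots,\infty)$ comes from a path on $n-1$ vertices, so its coordinates are finite. Hence each coordinate of a $\phi$-orbit equals $\infty$ at most once. In particular, every point is mapped into $\RR^{D-1}$ by all large powers of $\phi$.

\emph{Step 1: $Y$ contains curves.} Fix $i\ge2$ and $y\in Y$, and consider $W_i^n\phi^L(y)$ as $n\to\infty$. Each coordinate in which $W_i$ is not conjugate to a rotation converges. In the remaining coordinates, the limit points form an orbit of a closed subgroup of a torus of rotations. By Lemma~\ref{lem:rotation}(b), this subgroup projects onto the full rotation group in coordinate $i$. So it contains a one-parameter subgroup that moves coordinate $i$. By (3) and (1), $Y\cap\RR^{D-1}$ contains a smooth curve whose velocity has nonzero $i$-th coordinate.

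\emph{Step 2: $Y$ has an interior point.} Among the smooth submanifolds of $\RR^{D-1}$ contained in $Y$, take $Z$ of largest dimension, and let $V$ be one of its tangent spaces. Let $V'$ be a tangent space of any such submanifold $Z'$. Then $Z+Z'$ contains a submanifold of dimension $\dim(V+V')$. By (2) and (1), so does $Y\cap\RR^{D-1}$. Therefore $V'\subseteq V$. In particular, all submanifolds of largest dimension have tangent space $V$ at every point. By Step 1, no coordinate vanishes identically on $V$.

We can thus choose $z\in Z$ avoiding any finite list of values in each coordinate. Choose it so that $y=\phi(z)$ and $\phi(y)$ are finite and $y_i\ne(\theta_i\pm\theta_j)/2$ for all $i\ne j$. By (1), the derivatives of $\phi$ at $z$ and at $y$ preserve $V$. These derivatives are $\diag(y_j^2)$ and $\diag((\theta_j-y_j)^{-2})$. No two coordinates $i\ne j$ have equal entries in both matrices. Indeed, since $\theta_i\ne\pm\theta_j$, the equations $y_i^2=y_j^2$ and $(\theta_i-y_i)^2=(\theta_j-y_j)^2$ force $y_i=(\theta_i\pm\theta_j)/2$. So the two matrices generate the algebra of all diagonal matrices. It follows that $V$ is a coordinate subspace, and hence $V=\RR^{D-1}$.

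\emph{Step 3: $Y$ is the whole torus.} By Step 2, $Y$ contains a box, that is, a product of nondegenerate arcs. Take a box in $Y$ with as many sides equal to $\PP$ as possible, and suppose that side $i$ is not $\PP$. By (3) and Lemma~\ref{lem:rotation}(b), we can move it to a box $B\subseteq Y$ with the same full sides whose $i$-th side is a neighborhood of $\infty$. Every real number is the sum of two finite points of such a neighborhood. Apply (2) to the finite points of $B$ and take the closure. This gives a box in $Y$ with one more full side, a contradiction.
\end{proof}

\section{Realizing the spectral radius exactly}\label{sec:exact}

Let $K=\QQ(\lambda^2)$ and $\mathcal O=\ZZ[\lambda^2]$. Embed $K$ in the ring $\RR^D$ by $\lambda^2\mapsto(\theta_1^2,\dots,\theta_D^2)$. Then $\mathcal O$ is a lattice and $K$ is dense. In this section $\norm\cdot$ is the maximum norm.

We describe a graph with an eigenvector by listing pairs $(x,y)\in K^2$. Up to scaling, a pair records the values at the two ends of an edge, and the eigenvalue equations become the following two relations.

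\begin{definition}
Fix $\nu\in\mathcal O$ and $\mathcal C\subseteq K^2$. A \emph{triple} is a list of points $(x,y_1),(x,y_2),(x,y_3)$ of $K^2$ with $y_1+y_2+y_3=\nu x$. A \emph{quadruple} is a list of points $(x_1,y),(x_2,y),(x_3,y'),(x_4,y')$ of $K^2$ whose average lies in $\mathcal C$ and which satisfies $y-x_1-x_2=y'-x_3-x_4$.
\end{definition}

\begin{lemma}\label{lem:exact}
Let $\Omega\subseteq\RR^{2D}$ be an open neighborhood of $(3,\nu)$, and suppose that $\mathcal C$ is dense in $\Omega$. Then some nonempty finite multiset of points of $\Omega\cap K^2$ can be partitioned into triples and can also be partitioned into quadruples.
\end{lemma}

\begin{proof}
Both linear relations are invariant under translation by $(3,\nu)$. So we translate $\Omega$ and $\mathcal C$, and assume instead that $0\in\Omega$. Choose $\delta>0$ so small that, with $R=(\norm\nu+1)\delta$,
\[
P=\{(x,y):\norm x\le\delta,\ \norm y\le R\}\subseteq\Omega .
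\]
Let $\Lambda_n=\frac1{n!}\mathcal O$ and $P_n=P\cap\Lambda_n^2$. The sets $P_n$ are finite, and each element of $K$ lies in $\Lambda_n$ for all large $n$. For large $n$, every $(x,y)\in P_n$ has the following two completions inside $P_n$.
\begin{enumerate}
\item[(T)] A triple $(x,y),(x,y_2),(x,y_3)$ with $\norm{y_2},\norm{y_3}\le R-\delta/3$.
\item[(Q)] A quadruple $(x,y),(x_2,y),(x_3,y'),(x_4,y')$ with $\norm{x_2},\norm{x_3},\norm{x_4}\le4\delta/5$ and $\norm{y'}\le R-\delta/3$.
\end{enumerate}
For (T), split $\nu x-y$ into two nearly equal elements of $\Lambda_n$, and note that $\norm{\nu x-y}\le2R-\delta$.

For (Q), start with the real solution $x_2=-x/2$, $y'=(1-\delta/R)y$, $x_3=x_4=x/4-\delta y/(2R)$ of the linear relation. It has $\norm{x_j}\le3\delta/4$ and $\norm{y'}\le R-\delta$, and its average lies in $P$. In general, the solutions with first point $(x,y)$ and average $(\bar x,\bar y)$ are given by
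\[
y'=2\bar y-y,\qquad x_2=y-x-z,\qquad x_3+x_4=y'-z,\qquad\text{where }z=\bar y-2\bar x .
\]
Fix a sufficiently fine finite net of $P$ consisting of points of $\mathcal C$. For large $n$ it lies in $\Lambda_n^2$. Move the average to the nearest point of the net, and split $y'-z$ nearly equally in $\Lambda_n$. This gives (Q).

Suppose that the lemma fails. Apply Gordan's theorem of the alternative to the multiplicity vectors of the triples in $P_n$ and the negatives of the multiplicity vectors of the quadruples in $P_n$. A nontrivial nonnegative dependence among them could be taken integral, and would give the required multiset. So there is a function $\psi_n\colon P_n\to\RR$ such that
\begin{equation}\label{eq:dual}
\text{$\psi_n$ has positive sum on every triple in $P_n$ and negative sum on every quadruple in $P_n$.}
\end{equation}
Normalize so that $\max\abs{\psi_n}=1$. We will show that $\max\abs{\psi_n}\to0$ along a subsequence.

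Extend $\psi_n$ by zero to $\Lambda_n^2$, and then to a function on $\RR^{2D}$ that is constant on lattice cells. Pass to a subsequence along which $\psi_n$ converges weak-$*$ in $L^\infty$ to some $\psi$, which vanishes outside $P$. For $0<\eta\le\eta_0:=\delta/(10\norm\nu+20)$, let $\xi,\xi',\xi''$ be independent and uniform on $\Lambda_n\cap[-\eta,\eta]^D$. For fixed $\eta$ and fixed $B\in\mathrm{GL}_2(\mathcal O)$, as $n\to\infty$,
\begin{equation}\label{eq:average}
\EE\,\psi_n\bigl(p+B(\xi,\xi')\bigr)=\bigl(\text{mean of $\psi$ on }p+B[-\eta,\eta]^{2D}\bigr)+o(1)
\end{equation}
uniformly in $p\in P_n$. To see this, note that $B$ is an automorphism of $\Lambda_n^2$, so the random point is uniform on the lattice points of the parallelepiped. The convergence is uniform because the indicator functions of these parallelepipeds, for $p\in P$, form a compact subset of $L^1$.

\emph{Step 1: $\psi=0$ almost everywhere.} Let $p_0$ be a Lebesgue point of $\psi$ in the interior of $P$. For small $\eta$, choose $p=(x,y)\in\mathcal C$ within distance $\eta$ of $p_0$. For large $n$, the points
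\[
p+(\xi,\xi'),\quad p+(\xi'-\xi,\xi'),\quad p-(\xi,\xi'),\quad p-(\xi'-\xi,\xi')
\]
form a quadruple in $P_n$. Take expectations in \eqref{eq:dual} and use \eqref{eq:average}. Letting $n\to\infty$ and then $\eta\to0$ gives $4\psi(p_0)\le0$. So $\psi\le0$ almost everywhere.

With $y_2,y_3$ from (T), the points
\[
(x+\xi,\,y+\xi'),\quad(x+\xi,\,y_2+\xi''),\quad(x+\xi,\,y_3+\nu\xi-\xi'-\xi'')
\]
form a triple in $P_n$. Conditionally on $\xi'$, the last two have the form in \eqref{eq:average}; this uses $\nu\in\mathcal O$. So the expectation of $\psi_n$ at each of them is at most $o(1)$. By \eqref{eq:dual}, the mean of $\psi$ on $p+[-\eta,\eta]^{2D}$ is nonnegative. Letting $\eta\to0$ gives $\psi(p_0)\ge0$.

\emph{Step 2: $\psi_n\to0$ uniformly.} Take $\eta=\eta_0$, which keeps all the points below in $P_n$. By Step 1, the left side of \eqref{eq:average} is $o(1)$. All the following estimates are uniform in $(x,y)\in P_n$.

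If $\norm x\le4\delta/5$ and $\norm y\le R-\delta/3$, then (T) gives the triple
\[
(x+\xi,\,y+\xi),\quad(x+\xi,\,y_2+\xi'),\quad(x+\xi,\,y_3+(\nu-1)\xi-\xi').
\]
Applying \eqref{eq:average} to the last two points, we get
\begin{equation}\label{eq:diag}
\EE\,\psi_n(x+\xi,y+\xi)\ge-o(1).
\end{equation}
Next, assume only that $\norm y\le R-\delta/3$. Perturbing (Q) without changing its average gives the quadruple
\[
(x,\,y+\xi),\quad(x_2+\xi,\,y+\xi),\quad(x_3+\xi',\,y'-\xi),\quad(x_4-\xi-\xi',\,y'-\xi).
\]
Applying \eqref{eq:diag} to the second point and \eqref{eq:average} to the last two, we get
\begin{equation}\label{eq:vert}
\EE\,\psi_n(x,y+\xi)\le o(1).
\end{equation}
Finally, let $(x,y)\in P_n$ be arbitrary. Applying \eqref{eq:vert} to the last two points of the triple $(x,y),(x,y_2+\xi),(x,y_3-\xi)$ gives $\psi_n(x,y)\ge-o(1)$. Since every point of $P_n$ lies in a quadruple, \eqref{eq:dual} now gives $\psi_n(x,y)\le o(1)$ as well. This contradicts $\max\abs{\psi_n}=1$.
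\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
For an integer $\ell\ge2$ and a $\lambda$-subcritical tree $T$, put
\[
\tau=\lambda s_\ell-3s_{\ell-1},\qquad\nu=\tau^2,\qquad\kappa_T=\tau\,(\lambda s_\ell-2s_{\ell-1}-s_\ell\, g_T),
\]
where $s_j$ and $g_T$ are evaluated at $\lambda$. Both $\nu$ and $\kappa_T$ are even functions of $\lambda$. So $\nu\in\mathcal O$ and $\kappa_T\in K$, and their $i$-th coordinates are obtained by substituting $\theta_i$ for $\lambda$.

As $\ell\to\infty$ we have $s_\ell\to\infty$ and $s_{\ell-1}/s_\ell\to\zeta_\lambda<\lambda/3$, so $\tau\to\infty$. Thus for large $\ell$ we have $\tau>0$ and $\nu\ne6$. By \eqref{eq:galois}, the formula for $\kappa_T$ applies an invertible, coordinatewise affine map of $\RR^D$ to $(g_T(\theta_i))_i$. The preimage of $\kappa_0=2\nu/(\nu-6)$ under this map has first coordinate
\[
\lambda-\frac{2s_{\ell-1}}{s_\ell}-\frac{2\tau}{(\tau^2-6)s_\ell}\ \longrightarrow\ \lambda-2\zeta_\lambda>\zeta_\lambda .
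\]
Fix a large $\ell$. By Proposition~\ref{prop:dense}, the elements $\kappa_T$ are dense in a neighborhood of $\kappa_0$ in $\RR^D$.

The map $(x,y)\mapsto(y-2x,\,2y/(y-2x))$ is a local homeomorphism at $(3,\nu)$, and it sends that point to $(\nu-6,\kappa_0)$. Its inverse maps points of $K^2$ to points of $K^2$. So for a small open neighborhood $\Omega$ of $(3,\nu)$, the set
\[
\mathcal C=\{(x,y)\in\Omega\cap K^2:\ 2y=\kappa_T(y-2x)\text{ for some $\lambda$-subcritical }T\}
\]
is dense in $\Omega$. Take $\Omega$ so small that $x$, $y$, and $y-2x$ have positive first coordinate on it. Let $X$ be the multiset from Lemma~\ref{lem:exact}, with its two partitions. From now on we regard elements of $K$ as real numbers, through the first coordinate.

We build a multigraph with a positive function $f$ on its vertices. Each triple $(x,y_1),(x,y_2),(x,y_3)$ gives a vertex $a$ with $f(a)=\tau x$. Each quadruple $(x_1,y),(x_2,y),(x_3,y'),(x_4,y')$ gives a path $b,u,b'$ with
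\[
f(b)=y,\qquad f(u)=\tau z,\qquad f(b')=y',\qquad\text{where }z=y-x_1-x_2=y'-x_3-x_4 .
\]
The average $(\bar x,\bar y)\in\mathcal C$ of the quadruple satisfies $\bar y-2\bar x=z$. So $z>0$, and $y+y'=\kappa_{T_u}z$ for some $\lambda$-subcritical tree $T_u$. Each member of $X$ gives one further edge. It joins the vertex $a$ of its triple to the vertex $b$ of its quadruple if it is one of the first two points there, and to $b'$ otherwise. Counting edges with multiplicity, we have
\begin{equation}\label{eq:skeleton}
\sum_{w\sim v}f(w)=\tau f(v)\ \text{ at each vertex $v$ of degree $3$},\qquad\sum_{w\sim u}f(w)=\frac{\kappa_{T_u}}\tau f(u)\ \text{ at each vertex $u$}.
\end{equation}

Replace each edge $vw$ by a path of length $\ell$, and give its $j$-th vertex the value $(s_{\ell-j}f(v)+s_jf(w))/s_\ell$. Join each $u$ to the root $o$ of a copy of $T_u$, and give that copy the values $f(u)(\lambda I-A_{T_u})^{-1}\one_o$. These are positive, and the value at the root is $g_{T_u}(\lambda)f(u)$. We obtain a finite simple graph $G$ with a positive function $f$.

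The equation $A_Gf=\lambda f$ holds inside the paths and on the trees by construction. At an original vertex $v$, the path that replaces $vw$ contributes $(s_{\ell-1}f(v)+f(w))/s_\ell$ to $(A_Gf)(v)$. So the equation at $v$ follows from \eqref{eq:skeleton} and the definitions of $\tau$ and $\kappa_T$. By the Perron--Frobenius theorem, $\lambda_1(G)=\lambda$.
\end{proof}

\section{Switching to polynomial degree}\label{sec:switch}

The last ingredient is Theorem~\ref{thm:switch}. Following Balla~\cite{Balla}, we use the Frobenius inner product on matrices.

\begin{proof}[Proof of Theorem~\ref{thm:switch}]
Choose unit vectors $v_1,\dots,v_N$ on the lines with $\langle v_1,v_j\rangle=\alpha$ for all $j>1$. The matrices $v_jv_j^\intercal$ have Gram matrix $(1-\alpha^2)I+\alpha^2J$. So if $\sum_jc_j=0$, then $X=\sum_jc_jv_jv_j^\intercal$ has squared Frobenius norm at most $\sum_jc_j^2$.

Suppose that $i>1$ has $a>0$ neighbors and $b>0$ non-neighbors outside $\{1,i\}$. Take $c_j=-1/a$ on the former, $c_j=1/b$ on the latter, and $c_1=c_i=0$. Then $v_1^\intercal Xv_i=2\alpha^2$, so $4\alpha^4\le1/a+1/b$. Hence $\min\{a,b\}\le t:=\alpha^{-4}$.

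We can therefore partition $\{2,\dots,N\}$ into a set $U$ of vertices with at most $t$ neighbors and a set $W$ of vertices with at most $t$ non-neighbors in $\{2,\dots,N\}$. Counting the edges and non-edges between them gives $\abs U\abs W\le t(\abs U+\abs W)$. So one of the two sets has size at most $2t$.

If $\abs W\le2t$, then negating the vectors in $W$ makes every degree at most $3t$. Suppose instead that $\abs U\le2t$. A clique has at most $1+1/\alpha$ vertices, since the sum of its vectors has nonnegative squared norm. A greedy choice finds a clique of size at least $\abs W/(t+1)$ in $W$. So every degree is at most $N-1\le2t+(t+1)(1+1/\alpha)\le6\alpha^{-5}$.
\end{proof}

\section{Further remarks}

Balla and Buci\'c~\cite{BB} raised the possibility that the formula in Corollary~\ref{cor:odd} holds as soon as $d$ is polynomial in $k$. Wenger graphs show that it does not.

\begin{proposition}
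There is $c>0$ such that, for infinitely many $k$, some $d\ge k^{c\log k/\log\log k}$ satisfies $N_{1/(2k-1)}(d)>kd/(k-1)$.
\end{proposition}

\begin{proof}
For a prime power $q$ and $1\le r<q$, the Wenger graph is a connected $q$-regular bipartite graph on $N=2q^{r+1}$ vertices. Its second eigenvalue is $\sqrt{rq}$, with multiplicity $m=(q-1)\binom qr$ \cite{CLL}. Let $r$ be a large square, let $q$ be the least power of $4$ exceeding $(8\,r!)^2$, and let $k=\sqrt{rq}+1$. By regularity, \eqref{eq:gram} holds with $\lambda=k-1$ and $d=N-m$. Since $m\ge N/(4\,r!)>N/k$, we have $N>kd/(k-1)$. Finally, $d\ge q^{r+1}\ge k^r$ and $\log k=\Theta(r\log r)$.
\end{proof}

\begin{question}
Is the true threshold in Corollary~\ref{cor:odd} quasipolynomial in $k$?
\end{question}

For the angles in Theorem~\ref{thm:lower}, the error term has an exponent strictly between $0$ and $1$, but our bounds do not determine it.

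\begin{question}
If $k(\lambda)=\infty$, what is the infimum of the $\gamma$ for which $N_\alpha(d)=d+O_\alpha(d^\gamma)$?
\end{question}

Theorem~\ref{thm:realize} tells us from the minimal polynomial of $\lambda>3/\sqrt2$ which case of Theorem~\ref{thm:main} applies. Its proof uses compactness and gives no explicit bound on the size of the graph.

\begin{question}
How large can a finite $k(\lambda)$ be, in terms of $\lambda$ and its algebraic degree?
\end{question}

\end{document}
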